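\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Locally $\ell_1$ metrics and linear programs for sparsest cut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear programming hierarchies for graph partitioning produce metrics on $n$ points in which every $k$ points embed isometrically in $\ell_1$. Charikar, Makarychev and Makarychev showed that such metrics embed in $\ell_1$ with distortion $O(\log(n/k))$. They proved that this bound is tight when the local embeddings are allowed a fixed error, and left a gap in the isometric case. We show that the bound is not tight in that case. Every such metric embeds in Euclidean space, and hence in $\ell_1$, with distortion $O(\log n\,\log\log n/\sqrt{\log k})$. We also show that, for every fixed $\delta>0$, a linear program of size $\exp(O(n^\delta\log n))$ approximates uniform sparsest cut within a factor $O(\sqrt{\log n})$. This matches the semidefinite programming guarantee of Arora, Rao and Vazirani.
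\end{abstract}

\section{Introduction}

A cut in a graph defines a distance on the vertices, equal to one for separated pairs and zero otherwise. Nonnegative combinations of these distances are exactly the finite $\ell_1$ semimetrics. Optimizing over them is intractable, so relaxations enforce only some of their properties. Enforcing the triangle inequality gives a linear program that approximates the sparsest cut within a factor $O(\log n)$ \citep{LR,LLR}. Requiring also that the metric have \emph{negative type}, meaning that its square root is Euclidean, gives a semidefinite program and improves the factor to $O(\sqrt{\log n})$ \citep{ARV,CNR}.

Linear programming hierarchies strengthen the triangle inequality in a different way. They produce metrics that are \emph{$k$-locally $\ell_1$}: every subset of at most $k$ points embeds isometrically in $\ell_1$. \citet{ALNRRV} asked how well such a metric must embed as a whole. \citet{CMM} proved that the worst-case distortion lies between
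\[
\Omega\Big(\frac{\log n}{\log k+\log\log n}\Big)\qquad\text{and}\qquad O\Big(\log\frac nk\Big).
\]
They also showed that the upper bound is tight if the local embeddings may have any fixed distortion greater than one. For $k\le n^{0.99}$, that upper bound is of the same order as the bound of \citet{Bourgain} for arbitrary metrics. This leaves open whether exact local constraints of such sizes improve the order of the distortion at all.

In this paper, we show that they do. Throughout, $(X,d)$ is a metric space with $n\ge16$ points, $3\le k\le n$, logarithms are natural, and
\[
D=\frac{\log n}{\log k},\qquad \gamma=\sqrt{D\log(8D)}.
\]
We prove that every $k$-locally $\ell_1$ metric embeds in Euclidean space with distortion
\begin{equation}\label{eq:main}
O\big(\gamma\sqrt{\log n\,\log\log n}\big)\le O\Big(\frac{\log n\,\log\log n}{\sqrt{\log k}}\Big),
\end{equation}
and with average distortion $O(\gamma\sqrt{\log n})$. All implied constants are absolute. The proof uses only that every $k$ points have negative type.

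These bounds have two main consequences. First, the distortion is $o(\log n)$ as soon as $\log k/(\log\log n)^2\to\infty$. Exact and approximate local embeddability therefore behave differently over a wide range of $k$. Second, for $k=n^\delta$ with $\delta$ fixed, the $k$-local linear program for uniform sparsest cut has integrality gap $O(\sqrt{\log n})$. We do not determine the exact order of the worst-case $\ell_1$ distortion.

The remainder of this section reviews related work. In Section~\ref{sec:communities}, we decompose a weighted graph into overlapping communities, each of which mixes rapidly. In Section~\ref{sec:latent}, we assign latent Euclidean positions to the points for each community. Section~\ref{sec:global} assembles these positions into a global embedding and treats sparsest cut. We conclude with a discussion in Section~\ref{sec:discussion}. The step that combines different distance scales is given in the supplementary materials.

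\subsection{Related work}

Two lines of work are closest to ours. The first concerns metrics that have negative type globally, the case $k=n$. \citet{ARV} obtained average distortion $O(\sqrt{\log n})$, and \citet{CGR} obtained the corresponding embedding at a single distance scale. \citet{ALN} combined the scales using the measured descent method of \citet{KLMN}, and \citet{CNR} reached the optimal distortion $O(\sqrt{\log n})$. We claim no improvement when $k=n$, and our way of combining scales is an adaptation of \citet{ALN}. These arguments start from a single configuration of vectors representing the whole metric, which a local hypothesis does not supply.

The second line concerns linear programs of subexponential size. \citet{OS} used local positive semidefiniteness on trees of random walks to refute large cuts in expanders. \citet{HST} obtained nontrivial approximations for Max-Cut on all graphs by combining this idea with global correlation rounding \citep{BRS,GS} and graph decompositions of the kind introduced by \citet{ABS}. We follow this general plan. Lemma~\ref{lem:pivot} is the standard global correlation argument, and inequality~\eqref{eq:double} is a simple form of the random walk argument of \citet{OS}.

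Our setting requires finer quantitative control. We obtain it from a variational decomposition that gives each community a logarithmic Sobolev inequality. Decompositions of a measure at a small cost in entropy appear in a different context in \citet{Eldan}. We then bound the displacement of the random walk by its entropy, as is customary for random walks on groups \citep{EK}. This estimate produces the factor $\sqrt{\log k}$ in \eqref{eq:main}.

\section{Decomposition into communities}\label{sec:communities}

In this section the metric plays no role. For a symmetric weight $\omega:X\times X\to[0,\infty)$ and a probability measure $\nu$ on $X$, write
\begin{align*}
\cE_\omega(f,g)&=\tfrac12\sum_{x,y}\omega(x,y)(f(x)-f(y))(g(x)-g(y)), &\cE_\omega(f)&=\cE_\omega(f,f),\\
\Ent_\nu(f)&=\E_\nu[f\log f]-\E_\nu[f]\log\E_\nu[f], & H(\nu)&=-\sum_x\nu(x)\log\nu(x).
\end{align*}

Fix $\omega$ and a probability measure $\pi$ of full support. No relation between them is assumed. A \emph{decomposition} is a finite family of nonzero functions $w_i:X\to[0,1]$ with $\sum_iw_i^2=1$. We regard $w_i(x)^2$ as the probability that $x$ belongs to community $i$. The mass, distribution and edge weights of that community are
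\[
m_i=\E_\pi[w_i^2],\qquad \nu_i(x)=\frac{\pi(x)w_i(x)^2}{m_i},\qquad q_i(x,y)=\frac{\omega(x,y)w_i(x)w_i(y)}{m_i}.
\]
The Cauchy--Schwarz inequality and a direct expansion give, respectively,
\begin{equation}\label{eq:budget}
\sum_im_iq_i\le\omega,\qquad 0\le\sum_i\Ent_\pi(w_i^2)=H(\pi)-\sum_im_iH(\nu_i).
\end{equation}

\begin{lem}\label{lem:communities}
Let $h>0$ satisfy $h\ge H(\pi)$. There is a decomposition with $\sum_i\cE_\omega(w_i)\le1$ such that, for every $i$ and every real function $f$,
\begin{equation}\label{eq:lsi}
\Ent_{\nu_i}(f^2)\le h\,\cE_{q_i}(f).
\end{equation}
\end{lem}

\begin{proof}
Put $J(w)=\Ent_\pi(w^2)-h\,\cE_\omega(w)$, and choose a decomposition maximizing $\sum_iJ(w_i)$. To see that one exists, note that decompositions correspond to convex combinations $\sum_im_i\nu_i=\pi$, and that $J(w_i)=m_iJ(\sqrt{\nu_i/\pi})$. The function $\nu\mapsto J(\sqrt{\nu/\pi})$ is continuous on the probability simplex, so the convex hull of its graph is compact.

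The decomposition with a single community has value zero. Hence
\[
h\sum_i\cE_\omega(w_i)\le\sum_i\Ent_\pi(w_i^2)\le h.
\]

Now split $w_i$ into $w_ia$ and $w_ib$, where $a,b\ge0$ and $a^2+b^2=1$. Expanding the definitions gives
\begin{align*}
\Ent_\pi(w_i^2a^2)+\Ent_\pi(w_i^2b^2)-\Ent_\pi(w_i^2)&=m_i\big(\Ent_{\nu_i}(a^2)+\Ent_{\nu_i}(b^2)\big),\\
\cE_\omega(w_ia)+\cE_\omega(w_ib)-\cE_\omega(w_i)&=m_i\sum_{x,y}q_i(x,y)\big(1-a(x)a(y)-b(x)b(y)\big)\\
&=m_i\big(\cE_{q_i}(a)+\cE_{q_i}(b)\big).
\end{align*}
Maximality and $\Ent_{\nu_i}(b^2)\ge0$ imply $\Ent_{\nu_i}(a^2)\le h(\cE_{q_i}(a)+\cE_{q_i}(b))$. Take $a=\sqrt\theta\,|f|$ and $b=\sqrt{1-\theta f^2}$ for small $\theta>0$. Then $\cE_{q_i}(a)\le\theta\,\cE_{q_i}(f)$ and $\cE_{q_i}(b)=O(\theta^2)$. Dividing by $\theta$ and letting $\theta\to0$ proves \eqref{eq:lsi}.
\end{proof}

\section{Latent positions within a community}\label{sec:latent}

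From now on, we assume that every $k$ points of $X$ have negative type. This holds for $k$-locally $\ell_1$ metrics, because each cut semimetric is a squared Euclidean distance. In this section we also assume $k\ge k_0=10^{16}$. We have not optimized any constants.

Fix a scale $\Delta>0$ and put
\[
A(x,y)=\exp(-d(x,y)/\Delta).
\]
Call a symmetric kernel \emph{$j$-positive} if all its principal submatrices of order at most $j$ are positive semidefinite. The Gaussian kernel on Euclidean space is positive semidefinite \citep{Schoenberg}, so $A$ is $k$-positive.

We consider a single community $(\nu,q)$ satisfying \eqref{eq:lsi} with $h\le2\log n$, and write
\[
\ell=\sum_{x,y}q(x,y)\,d(x,y)^2 .
\]
Our aim is to represent $A$ by inner products of vectors, with a residual that is small on average under $\nu$.

\subsection{Choice of positions}

Let $N=\lfloor k/2\rfloor$, and write $\|R\|_\nu^2=\sum_{x,y}\nu(x)\nu(y)R(x,y)^2$.

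\begin{lem}\label{lem:pivot}
There is a map $u$ from $X$ to a Euclidean space such that the residual
\[
R(x,y)=A(x,y)-\langle u(x),u(y)\rangle
\]
is $(N+1)$-positive and satisfies $\|R\|_\nu^2\le1/N$.
\end{lem}

\begin{proof}
Start with $R_0=A$. Suppose that $s<N$, that $R_s$ is $(k-s)$-positive with diagonal at most one, and that $\|R_s\|_\nu^2>1/N$. Choose $z$ with $\sum_x\nu(x)R_s(x,z)^2>1/N$. Then $R_s(z,z)>0$, by $2$-positivity. Set
\[
u_s(x)=\frac{R_s(x,z)}{\sqrt{R_s(z,z)}},\qquad R_{s+1}(x,y)=R_s(x,y)-u_s(x)u_s(y).
\]
Taking Schur complements shows that $R_{s+1}$ is $(k-s-1)$-positive. The $\nu$-average of the diagonal starts at one, stays nonnegative, and decreases by more than $1/N$ at each step. The procedure therefore stops at some $s\le N-1$. Take $u=(u_0,\dots,u_{s-1})$, with $u=0$ if $s=0$.
\end{proof}

The positions are defined on all of $X$, including points outside the support of $\nu$. They satisfy $\|u(x)\|^2=1-R(x,x)\le1$ and
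\begin{equation}\label{eq:increments}
\|u(x)-u(y)\|^2+\big[R(x,x)+R(y,y)-2R(x,y)\big]=2-2A(x,y)\le\frac{2d(x,y)}{\Delta}.
\end{equation}
Both terms on the left are nonnegative.

\subsection{The random walk}

Let $(Y_t)$ be the stationary continuous-time Markov chain on the support of $\nu$ that jumps from $x$ to $y$ at rate $q(x,y)/\nu(x)$. It is reversible with Dirichlet form $\cE_q$, and \eqref{eq:lsi} forces it to be irreducible. Let $P_t$ be its semigroup. The density of its law at time $t$, started from $x$, is $p_t^x=P_t(\mathbf 1_x/\nu(x))$.

We use the hypercontractivity theorem of Gross in the form given by \citet[Theorem~3.5]{DSC}. For a finite reversible chain satisfying \eqref{eq:lsi}, the operator $P_t$ is a contraction from $L^2(\nu)$ to $L^r(\nu)$ whenever $2\le r\le1+\exp(4t/h)$.

\begin{lem}\label{lem:walk}
The walk has the following properties.
\begin{enumerate}
\item[(a)] For every $t\ge0$, $\ \E\,d(Y_0,Y_t)\le\sqrt{t\,\ell\,H(\nu)/2}$.
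\item[(b)] For $T=\tfrac14h\log(8D)$, $\ \sum_x\nu(x)\|p_T^x\|_{L^2(\nu)}^2\le k^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $G(t)=\sum_x\nu(x)\cE_q(\sqrt{p_t^x})$. The nonnegative quantity $\sum_x\nu(x)\Ent_\nu(p_t^x)$ equals $H(\nu)$ at time zero. Its derivative is
\[
-\sum_x\nu(x)\,\cE_q(p_t^x,\log p_t^x)\le-4G(t),
\]
because $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$. Hence $\int_0^\infty G\le H(\nu)/4$.

Next, the triangle inequality gives
\[
\frac{d}{dt}\E\,d(Y_0,Y_t)=-\sum_x\nu(x)\,\cE_q\big(p_t^x,d(x,\cdot)\big)
\le\frac12\sum_{x,y,z}\nu(x)q(y,z)\,|p_t^x(y)-p_t^x(z)|\,d(y,z).
\]
Factor the difference of densities as a difference of square roots times their sum. Stationarity gives $\sum_x\nu(x)p_t^x(y)=1$, so
\[
\sum_x\nu(x)\Big(\sqrt{p_t^x(y)}+\sqrt{p_t^x(z)}\Big)^2\le4 .
\]
By Cauchy--Schwarz, the derivative is at most $\frac12\sqrt{2G(t)}\sqrt{4\ell}=\sqrt{2\ell G(t)}$. Integrating and applying Cauchy--Schwarz in time proves (a).

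(b) Let $r=1+8D$. By hypercontractivity and duality, $P_T$ is a contraction from $L^{r/(r-1)}(\nu)$ to $L^2(\nu)$. Thus $\|p_T^x\|_{L^2(\nu)}\le\nu(x)^{-1/r}$. By concavity, $\sum_x\nu(x)^{1-2/r}\le n^{2/r}\le k^{1/4}$.
\end{proof}

\subsection{Size of the residual}

Lemma~\ref{lem:pivot} makes the residual small on independent pairs. We now show that it is also small on the diagonal. Otherwise, local positivity would preserve a correlation along the walk beyond the time at which Lemma~\ref{lem:walk}(b) rules it out.

\begin{lem}\label{lem:residual}
The residual in Lemma~\ref{lem:pivot} satisfies
\[
\sum_x\nu(x)R(x,x)\le k^{-1/8}+\frac{4\gamma\sqrt{\ell H(\nu)}}{\Delta}.
\]
\end{lem}

\begin{proof}
Put $f(t)=\E R(Y_0,Y_t)$. We must bound $f(0)$, and may assume it is positive. Let $g(t)=f(t)/f(0)$.

Draw $x$ from $\nu$, and let $Z_1,\dots,Z_N$ be the endpoints of $N$ independent walks of duration $t$ from $x$. By reversibility, $\E R(Z_a,Z_b)=f(2t)$ for $a\ne b$. Apply $(N+1)$-positivity with coefficient $1$ at $x$ and coefficient $-c/N$ at each $Z_a$. Taking expectations gives
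\[
1-2c\,g(t)+c^2\Big[\Big(1-\frac1N\Big)g(2t)+\frac1N\Big]\ge0\qquad\text{for all real }c.
\]
The expression in brackets is therefore at least $g(t)^2$. In particular,
\begin{equation}\label{eq:double}
g(2t)\ge g(t)^2-1/N\qquad\text{whenever the right side is positive.}
\end{equation}

Let $s$ be the largest integer with $4^{2^s}\le k^{1/4}$, so that $2^s\ge(\log k)/12$. With $T$ as in Lemma~\ref{lem:walk}, put $t_0=2^{-s}T$. Since $h\le2\log n$, we have $t_0\le6\gamma^2$.

Suppose first that $g(t_0)<1/2$. Then \eqref{eq:increments} and Lemma~\ref{lem:walk}(a) give
\[
f(0)\le2\big(f(0)-f(t_0)\big)\le\frac{2\,\E\,d(Y_0,Y_{t_0})}{\Delta}\le\frac{2\gamma\sqrt{3\ell H(\nu)}}{\Delta}.
\]

Suppose instead that $g(t_0)\ge1/2$. Since $1/N\le2k^{-1/4}$, induction using \eqref{eq:double} gives $g(2^at_0)\ge2\cdot4^{-2^a}$ for $0\le a\le s$. Thus $g(T)\ge2k^{-1/4}$. On the other hand, Cauchy--Schwarz and Lemma~\ref{lem:walk}(b) give
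\[
f(T)=\sum_{x,y}\nu(x)\nu(y)R(x,y)p_T^x(y)\le N^{-1/2}k^{1/8}\le2k^{-3/8}.
\]
Hence $f(0)=f(T)/g(T)\le k^{-1/8}$.
\end{proof}

\subsection{Lipschitz smoothing}

Inequality \eqref{eq:increments} controls the squares of the distances between positions, whereas an embedding must control the distances themselves. The next lemma makes this conversion. It takes the place of the chaining argument of \citet{ARV}.

Let $\xi$ be a standard Gaussian vector in the space containing the positions. For $\varphi\in L^2(\xi)$, put $\Pi\varphi=\E[\varphi\,\xi]$. Bessel's inequality gives $\|\Pi\varphi\|\le\|\varphi\|_{L^2}$.

\begin{lem}\label{lem:smooth}
For every nonempty $S\subseteq X$ and every $\zeta>0$, there is a $(1/\zeta)$-Lipschitz map $\varphi$ from $X$ to the unit ball of $L^2(\xi)$ such that
\[
\|\Pi\varphi(x)-u(x)\|^2\le\frac{2\zeta\sqrt{2\log|S|}}{\Delta}\qquad\text{for all }x\in S.
\]
\end{lem}

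\begin{proof}
Define
\[
M_x(\xi)=\max_{z\in S}\Big\{\langle\xi,u(z)\rangle-\frac{d(x,z)}{\zeta}\Big\},\qquad\varphi(x)=M_x-\E M_x .
\]
We have $|M_x-M_y|\le d(x,y)/\zeta$ pointwise, and centering does not increase $L^2$ norms. This proves the Lipschitz bound.

Let $z_x$ be a maximizer, chosen by a fixed rule. Then $\nabla M_x=u(z_x)$ almost everywhere. The Gaussian Poincar\'e inequality gives $\|\varphi(x)\|^2\le\E\|u(z_x)\|^2\le1$. Gaussian integration by parts gives $\Pi\varphi(x)=\E\,u(z_x)$.

If $x\in S$, comparing $z_x$ with $x$ shows that $d(x,z_x)\le\zeta\langle\xi,u(z_x)-u(x)\rangle$. Therefore
\[
\E\,d(x,z_x)\le\zeta\,\E\max_{z\in S}\langle\xi,u(z)\rangle\le\zeta\sqrt{2\log|S|}.
\]
Jensen's inequality and \eqref{eq:increments} give $\|\E\,u(z_x)-u(x)\|^2\le2\,\E\,d(x,z_x)/\Delta$, as required.
\end{proof}

\section{Global embeddings and sparsest cut}\label{sec:global}

We first combine the communities at a single distance scale. The embedding and integrality gap bounds then follow from this result.

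\begin{thm}\label{thm:scale}
Suppose that $k\ge k_0$ and that every $k$ points of $X$ have negative type. For every nonempty $S\subseteq X$ and every $\Delta>0$, there is a map $F$ from $X$ to the unit ball of a Euclidean space such that
\begin{align*}
\|F(x)-F(y)\|&\le700\,\gamma\sqrt{\log|S|}\;\frac{d(x,y)}{\Delta}&&\text{for all }x,y\in X,\\
\|F(x)-F(y)\|&\ge\tfrac12&&\text{for all }x,y\in S\text{ with }d(x,y)\ge\Delta.
\end{align*}
\end{thm}

\begin{proof}
Call the pairs in the second line \emph{far}. If there are none, take $F=0$. Otherwise, put
\[
h=2\log|S|,\qquad\zeta=\frac{\Delta}{200\,\gamma\sqrt h}.
\]
Since $\sqrt6/\zeta\le700\gamma\sqrt{\log|S|}/\Delta$, it suffices to achieve Lipschitz constant $\sqrt6/\zeta$.

After squaring, all the required inequalities are affine in the Gram matrix of $F$. The Gram matrices with diagonal at most one form a compact convex set. By the minimax theorem, it is therefore enough to prove an averaged statement. Let $\alpha$ be a symmetric probability measure on pairs of distinct points, and let $\beta$ be one on far pairs. We must find a map $F$ into the unit ball of a Hilbert space with
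\begin{equation}\label{eq:dual}
\E_\alpha\frac{\zeta^2\|F(x)-F(y)\|^2}{d(x,y)^2}\le6,\qquad\E_\beta\|F(x)-F(y)\|^2\ge\frac14 .
\end{equation}

Set $\omega(x,y)=\alpha(x,y)\zeta^2/d(x,y)^2$ for $x\ne y$, and $\omega(x,x)=0$. Then $\sum\omega\,d^2=\zeta^2$. The marginal $\bar\beta$ of $\beta$ is supported on $S$, so $H(\bar\beta)\le h/2$. Mixing in a sufficiently small multiple of the uniform measure gives a probability measure $\pi$ of full support with $H(\pi)\le h$ and $\bar\beta\le2\pi$.

Apply Lemma~\ref{lem:communities} to $\omega$, $\pi$ and $h$. For community $i$, let $\ell_i$, $u_i$, $R_i$ and $\varphi_i$ be as in Section~\ref{sec:latent}. Define
\[
F(x)=\bigoplus_iw_i(x)\varphi_i(x),\qquad U(x)=\bigoplus_iw_i(x)u_i(x),\qquad\eta(x)=\sum_iw_i(x)^2R_i(x,x).
\]
Then $\|F(x)\|\le1$ and
\[
\|F(x)-F(y)\|^2\le2\sum_i(w_i(x)-w_i(y))^2+\frac{2d(x,y)^2}{\zeta^2}.
\]
Summing against $\omega$ gives at most $4\sum_i\cE_\omega(w_i)+2\le6$. This is the first inequality in \eqref{eq:dual}.

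For the second, \eqref{eq:budget} gives $\sum_im_i\ell_i\le\zeta^2$ and $\sum_im_iH(\nu_i)\le h$. By Lemma~\ref{lem:residual} and Cauchy--Schwarz,
\[
\E_\pi\eta\le k^{-1/8}+\frac{4\gamma}{\Delta}\sum_im_i\sqrt{\ell_iH(\nu_i)}\le0.01+\frac{4\gamma\zeta\sqrt h}{\Delta}=0.03 .
\]
Hence $\E_{\bar\beta}\,\eta\le0.06$. Since $|R_i(x,y)|\le\sqrt{R_i(x,x)R_i(y,y)}$, we have
\[
\|U(x)\|^2=1-\eta(x),\qquad\langle U(x),U(y)\rangle\le A(x,y)+\tfrac12\big(\eta(x)+\eta(y)\big).
\]
On far pairs $A(x,y)\le1/e$, and so
\[
\E_\beta\|U(x)-U(y)\|^2\ge2-2/e-4(0.06)>1 .
\]

Finally, apply the contraction $\Pi$ in each summand of $F$. For $x\in S$, Lemma~\ref{lem:smooth} gives
\[
\|\Pi F(x)-U(x)\|^2\le2\zeta\sqrt h/\Delta\le1/100 .
\]
Thus $\|F(x)-F(y)\|\ge\|U(x)-U(y)\|-1/5$ on far pairs. The triangle inequality in $L^2(\beta)$ gives $\E_\beta\|F(x)-F(y)\|^2\ge(4/5)^2$, which completes \eqref{eq:dual}.
\end{proof}

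\begin{thm}\label{thm:embed}
There is an absolute constant $C$ with the following property. If $3\le k\le n$ and every $k$ points of $X$ have negative type, then:
\begin{enumerate}
\item[(a)] $X$ embeds in Euclidean space with distortion at most $C\gamma\sqrt{\log n\,\log\log n}$;
\item[(b)] there is a $1$-Lipschitz map $\Phi$ from $X$ to Euclidean space with
\[
\sum_{x,y}\|\Phi(x)-\Phi(y)\|\ge\frac{1}{C\gamma\sqrt{\log n}}\sum_{x,y}d(x,y).
\]
\end{enumerate}
\end{thm}

\begin{proof}
Every $n$-point metric embeds in Euclidean space with distortion $O(\log n)$ \citep{Bourgain}. This proves both statements when $k<k_0$, since then $\gamma=\Omega(\sqrt{\log n})$. Assume $k\ge k_0$. Part (a) is deduced from Theorem~\ref{thm:scale} in the supplementary materials.

For (b), let $\bar d=n^{-2}\sum_{x,y}d(x,y)$. Suppose that some closed ball $B$ of radius $\bar d/4$ contains at least $n/2$ points, and take $\Phi(x)=d(x,B)$. Since $d(x,y)\le\Phi(x)+\Phi(y)+\bar d/2$, the average of $\Phi$ is at least $\bar d/4$. As $\Phi$ vanishes on $B$, the average of $|\Phi(x)-\Phi(y)|$ is at least $\bar d/8$.

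If there is no such ball, at least half of the ordered pairs have distance greater than $\bar d/4$. Apply Theorem~\ref{thm:scale} with $S=X$ and $\Delta=\bar d/4$, and rescale the map to be $1$-Lipschitz.
\end{proof}

We now turn to sparsest cut. An instance consists of nonnegative capacities $c(x,y)$ and demands $b(x,y)$ on pairs of distinct vertices, with the demands not all zero. It is \emph{uniform} if all demands equal one. Writing $\delta_W(x,y)=|\mathbf 1_W(x)-\mathbf 1_W(y)|$, its value is
\[
\mathrm{OPT}=\min_W\frac{\sum c\,\delta_W}{\sum b\,\delta_W},
\]
where the minimum is over cuts that separate positive demand.

Let $\mathrm{LP}_k$ be the minimum of $\sum c\,d$ subject to two conditions: $\sum b\,d=1$, and the restriction of $d$ to every $k$ vertices is a nonnegative combination of cut semimetrics. This is a linear program of size $n^{O(k)}$, and $\mathrm{LP}_k\le\mathrm{OPT}$. Any Sherali--Adams relaxation that supplies consistent distributions on the cuts of all $k$-sets is at least as strong.

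\begin{thm}\label{thm:lp}
For $3\le k\le n$, every instance on $n$ vertices satisfies
\[
\mathrm{OPT}\le C\gamma\sqrt{\log n\,\log\log n}\;\mathrm{LP}_k ,
\]
and every uniform instance satisfies $\mathrm{OPT}\le C\gamma\sqrt{\log n}\;\mathrm{LP}_k$. In particular, if $k\ge n^\delta$, the integrality gap for uniform instances is $O\big(\sqrt{\delta^{-1}\log(2/\delta)\log n}\big)$.
\end{thm}

\begin{proof}
Let $d$ be optimal for $\mathrm{LP}_k$. It satisfies the triangle inequality because $k\ge3$. Adding $\varepsilon>0$ to every distance between distinct vertices gives a $k$-locally $\ell_1$ metric $d_\varepsilon$.

Apply Theorem~\ref{thm:embed}(a) to $d_\varepsilon$, or part (b) for a uniform instance, and let $Q$ be the bound given there. We obtain a Euclidean semimetric $\rho\le d_\varepsilon$ with $\sum b\,\rho\ge1/Q$. Finite Euclidean semimetrics embed isometrically in $\ell_1$, so $\rho$ is a nonnegative combination of cut semimetrics. Consequently
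\[
\mathrm{OPT}\le\frac{\sum c\,\rho}{\sum b\,\rho}\le Q\sum c\,d_\varepsilon .
\]
Let $\varepsilon\to0$.
\end{proof}

\section{Discussion}\label{sec:discussion}

We have shown that exact local $\ell_1$ structure improves the global distortion well before $k$ reaches a power of $n$. Up to iterated logarithms, the bound $\log n/\sqrt{\log k}$ interpolates between the guarantee of the basic linear program and that of the semidefinite program. Exactness cannot be replaced by a fixed error: for local distortion $1+\varepsilon$, \citet{CMM} give a lower bound of order $\log(n/k)/\log(1/\varepsilon)$.

For $k=n^\delta$ with $\delta$ fixed, Theorem~\ref{thm:embed} is essentially sharp. The Hamming cube is an $\ell_1$ metric whose Euclidean distortion is of order $\sqrt{\log n}$ \citep{Enflo}, and its Poincar\'e inequality gives the same lower bound on average. Thus part (b) has the optimal order, and part (a) is optimal up to a factor $O(\sqrt{\log\log n})$. Under the negative type hypothesis, the same is true of part (a) with target $\ell_1$, by the lower bound of \citet{NY}.

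Two questions remain. For locally $\ell_1$ metrics embedded in $\ell_1$, there is still a gap between \eqref{eq:main} and the lower bound of \citet{CMM}. Also, our bounds give no improvement when $k$ is at most a fixed power of $\log n$. The loss there comes from the factor $\log(8D)$ in the mixing time of a community.

\clearpage
\centerline{\Large\bf Supplementary materials}
\appendix

\medskip
We prove Theorem~\ref{thm:embed}(a) for $k\ge k_0$, adapting the arguments of \citet{KLMN} and \citet{ALN}. All balls are closed.

\section{Maps adapted to local growth}

Let $\Delta_j=2^j$ for $j\in\mathbb Z$, and let $K_i=2^{4^{i+1}}$ for $i\ge0$. By Theorem~\ref{thm:scale}, there is a number $\Lambda\ge1$, with $\Lambda=O(\gamma)$, that has the following property. For every nonempty $S\subseteq X$ with $|S|\le2K_i$, some $(\Lambda2^i/\Delta_j)$-Lipschitz map from $X$ to the unit ball separates by at least $1/2$ all pairs of $S$ at distance at least $\Delta_j/2$. Put
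\[
\rho_i=\frac{1}{8\Lambda2^i}.
\]

We also use the standard padded decomposition \citep{Bartal}. There is a number $L\ge3$, with $L=O(\log n)$, such that for every $j$ there is a random partition of $X$ into cells of diameter at most $L\Delta_j$ in which each ball $B(x,3\Delta_j)$ lies in one cell with probability at least $1/2$.

\begin{lem}\label{lem:growth}
For all $j$ and $i$, there is a $(2\Lambda2^i/\Delta_j)$-Lipschitz map $\Psi_{j,i}$ from $X$ to the unit ball of a Hilbert space with the following property. If $\Delta_j\le d(x,y)<2\Delta_j$ and
\begin{equation}\label{eq:growth}
|B(z,L\Delta_j)|\le K_i\,|B(z,\rho_i\Delta_j)|\qquad\text{for }z=x,y,
\end{equation}
then $\|\Psi_{j,i}(x)-\Psi_{j,i}(y)\|\ge1/10$.
\end{lem}

\begin{proof}
Draw the partition. From each cell $V$, sample $2K_i$ independent uniform points, and let $F_V$ be the map above for this sample. For $z\in V$, put
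\[
\psi(z)=\min\{1,\,d(z,X\setminus V)/\Delta_j\}\,F_V(z),
\]
where the prefactor is one if $V=X$. Within a cell, $\psi$ has Lipschitz constant at most $(\Lambda2^i+1)/\Delta_j$. For $z,z'$ in different cells, both values have norm at most $d(z,z')/\Delta_j$. Hence $\psi$ is $(2\Lambda2^i/\Delta_j)$-Lipschitz. Let $\Psi_{j,i}(z)$ be the random vector $\psi(z)$, with the $L^2$ norm.

With probability at least $1/2$, the ball $B(x,3\Delta_j)$ lies in one cell $V$. The prefactors at $x$ and $y$ then equal one. By \eqref{eq:growth}, each of $B(x,\rho_i\Delta_j)$ and $B(y,\rho_i\Delta_j)$ contains at least a fraction $1/K_i$ of $V$. With conditional probability at least $(1-1/e)^2>1/3$, the first half of the sample meets the first ball and the second half meets the second.

The two sampled points are then at distance at least $\Delta_j/2$. Consequently
\[
\|\psi(x)-\psi(y)\|\ge\tfrac12-2\Lambda2^i\rho_i=\tfrac14 .
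\]
Therefore $\E\|\psi(x)-\psi(y)\|^2\ge1/96$.
\end{proof}

\section{Combining the scales}

Let $I$ be the largest integer with $4^I\le\log_2n$. For integers $1\le t\le\log_2n$, put
\[
r_t(z)=\min\{r:|B(z,r)|\ge2^t\}.
\]
Each $r_t$ is positive and $1$-Lipschitz.

Let $\chi_{j,i}$ be the continuous function that equals one on $[\rho_i\Delta_j,L\Delta_j]$, vanishes outside $[\rho_i\Delta_j/2,\,2L\Delta_j]$, and is linear on the two remaining intervals. Define
\[
a_{j,i}(z)=\min\Big\{1,\ 4^{-i}\sum_t\chi_{j,i}(r_t(z))^2\Big\},\qquad
\Phi(z)=\bigoplus_{j\in\mathbb Z}\ \bigoplus_{i=0}^{I}\Delta_j\,a_{j,i}(z)\big(1,\Psi_{j,i}(z)\big).
\]
Only finitely many summands are nonzero.

\paragraph{Upper bound.}
By Lemma~\ref{lem:growth},
\begin{equation}\label{eq:upper}
\|\Phi(x)-\Phi(y)\|^2\le8\Lambda^2d(x,y)^2\sum_{j,i}4^ia_{j,i}(x)^2+4\sum_{j,i}\Delta_j^2\big(a_{j,i}(x)-a_{j,i}(y)\big)^2 .
\end{equation}
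Let $M_j$ be the number of indices $t$ with $\rho_I\Delta_j/2<r_t(x)<2L\Delta_j$. Then
\[
\sum_i4^ia_{j,i}(x)^2\le\sum_i\min\{4^i,\,M_j^2/4^i\}\le3M_j .
\]
Each $t$ is counted by $O(\log(L/\rho_I))=O(\log\log n)$ values of $j$. The first sum in \eqref{eq:upper} is therefore $O(\log n\,\log\log n)$.

For the second sum, consider the curve $\Theta(r)=\big(\Delta_j2^{-i}\chi_{j,i}(r)\big)_{j,i}$. For fixed $i$ and almost every $r>0$, at most one coordinate is increasing, with slope $16\Lambda$. At most one is decreasing, with slope at most one in absolute value. Hence $\Theta$ is $17\Lambda\sqrt{I+1}$-Lipschitz. The function $v\mapsto\min\{1,\|v\|^2\}$ is $2$-Lipschitz, so the second sum is at most
\[
4\sum_t\|\Theta(r_t(x))-\Theta(r_t(y))\|^2=O\big(\Lambda^2\log n\,\log\log n\big)\,d(x,y)^2 .
\]
Thus $\Phi$ has Lipschitz constant $O(\gamma\sqrt{\log n\,\log\log n})$.

\paragraph{Lower bound.}
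Let $\Delta_j\le d(x,y)<2\Delta_j$. For $i\ge0$, put
\begin{align*}
N_i(z)&=\#\{t:\rho_i\Delta_j<r_t(z)\le L\Delta_j\}\\
&=\#\{t:|B(z,\rho_i\Delta_j)|<2^t\le|B(z,L\Delta_j)|\},
\end{align*}
and let $N_i=\max\{N_i(x),N_i(y)\}$. This sequence is nondecreasing and bounded by $\log_2n$.

The balls of radius $\rho_0\Delta_j$ about $x$ and $y$ are disjoint, and both lie within distance $L\Delta_j$ of either center. Enlarging the smaller one to radius $L\Delta_j$ therefore at least doubles its size. Hence $N_0\ge1$.

Let $i$ be the largest index with $N_i\ge4^i$. Then $i\le I$ and $N_i\le N_{i+1}<4^{i+1}$. For $z=x,y$, the ratio of the two ball sizes in \eqref{eq:growth} is at most $2^{N_i+1}\le K_i$. Lemma~\ref{lem:growth} therefore gives $\|\Psi_{j,i}(x)-\Psi_{j,i}(y)\|\ge1/10$.

Since $N_i\ge4^i$, we may assume that $a_{j,i}(x)=1$. Write $\theta=1-a_{j,i}(y)$. Looking only at the summand $(j,i)$ gives
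\[
\|\Phi(x)-\Phi(y)\|\ge\Delta_j\max\Big\{\theta,\ \frac1{10}-\theta\Big\}\ge\frac{\Delta_j}{20}\ge\frac{d(x,y)}{40}.
\]
Together with the upper bound, this proves Theorem~\ref{thm:embed}(a). \qed

\end{document}
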